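# Semisimple Zhu algebras, modular invariance and $C_2$-cofiniteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a strongly finitely generated vertex operator algebra of CFT type with semisimple Zhu algebra. We prove that its trace functions are modular invariant, with no hypothesis on $V/C_2(V)$. If $V$ is also simple and self-contragredient, and its irreducible modules are $C_1$-cofinite, we deduce that $V$ is $C_2$-cofinite and rational. In particular, every strongly finitely generated holomorphic vertex operator algebra of CFT type is $C_2$-cofinite.

## 1. Introduction

Throughout, $V=\bigoplus_{n\ge0}V_n$ is a vertex operator algebra over $\mathbb C$ of CFT type, so $V_0=\mathbb C\mathbf 1$. Write $Y(a,z)=\sum a_{(n)}z^{-n-1}$, and let $A(V)$ be Zhu's algebra.

We call $V$ *strongly finitely generated* if it is spanned by the monomials $a^1_{(-n_1)}\cdots a^s_{(-n_s)}\mathbf 1$, with $n_i\ge1$ and the $a^i$ in a finite set. A module $M$ is *$C_1$-cofinite* if the vectors $a_{(-1)}w$ with $a\in V_{>0}$, $w\in M$ span a subspace of finite codimension. We call $V$ *$C_2$-cofinite* if $C_2(V)=\operatorname{span}\{a_{(-2)}b\}$ has finite codimension.

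### Previous results

Dong and Jiang [DJ, Theorem 5.3] state that a simple $V$ is rational if and only if $A(V)$ is semisimple and all irreducible admissible modules are ordinary. The proof of their Theorem 3.4 treats $I\otimes_{A_n(V)}W$ as a submodule of $J\otimes_{A_n(V)}W$ for ideals $I\subset J$. I cannot justify this step, and I use no result of that paper.

The strongest established form of their criterion that I know is due to McRae.

**Theorem** ([M1, Main Theorem 3]). *An $\mathbb N$-graded, simple, self-contragredient, $C_2$-cofinite vertex operator algebra with semisimple Zhu algebra is rational.*

It is an open conjecture that rationality implies $C_2$-cofiniteness [Z, DLM1]. Sun and Yang [SY] recently proved it, by classification, when $V$ is generated by $V_1$ or strongly generated by $V_2$. The modular invariance theorems of [Z, DLM3], and their quasi-lisse versions [AK, AEL], assume finiteness properties of $V/C_2(V)$ beyond finite generation.

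### New results

In our main theorem, $C_2$-cofiniteness is a conclusion instead of a hypothesis.

**Theorem 1.** *Let $V$ be simple, self-contragredient and of CFT type. The following are equivalent.*

1. *$A(V)$ is semisimple, $V$ is strongly finitely generated, and every irreducible admissible module is $C_1$-cofinite.*
2. *$V$ is rational and $C_2$-cofinite.*
3. *$V$ is regular: every weak module is a direct sum of irreducible ordinary modules.*

The implications (3)$\Leftrightarrow$(2)$\Rightarrow$(1) are known [L, ABD, GN, DLM2]. The new implication is (1)$\Rightarrow$(2).

**Theorem 2.** *Let $V$ be strongly finitely generated and of CFT type. If $A(V)=\mathbb C$, then $V$ is $C_2$-cofinite and regular. This applies whenever $V$ is holomorphic, that is, rational with $V$ as its only irreducible module.*

**Theorem 3.** *Let $V$ be strongly finitely generated and of CFT type, with $A(V)$ semisimple. Let $M^1,\dots,M^r$ be its irreducible admissible modules. Then the functions*
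$$Z_i(v,\tau)=\operatorname{tr}_{M^i}o(v)q^{L_0-c/24},\qquad q=e^{2\pi i\tau},$$
*converge on the upper half-plane. There is a representation $\rho$ of $SL_2(\mathbb Z)$ such that $Z=(Z_i)$ satisfies*
$$Z(v,\gamma\tau)=(\gamma_{21}\tau+\gamma_{22})^k\rho(\gamma)Z(v,\tau)$$
*for all $v$ of weight $k$ in Zhu's square-bracket grading.*

I do not prove the statement of [DJ] in its full generality. Theorem 1 assumes CFT type, self-contragredience and strong finite generation, and it has "$C_1$-cofinite" in place of "ordinary". Its conclusion is stronger than theirs. These assumptions do not by themselves imply $C_2$-cofiniteness, since the Heisenberg algebra satisfies all of them.

### Outline

Sections 2 and 3 prove Theorem 3, using growth estimates in place of Zhu's differential equations. In Section 4, a nontrivial character of $V/C_2(V)$ produces torus correlation functions that vanish to a higher order than modularity allows. This proves Theorem 2. Section 5 proves the vanishing needed for modules other than $V$, using $p$-curvature.

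From now on $A(V)$ is semisimple. It has countable dimension, so it is finite-dimensional. We fix a finite set $S$ of homogeneous strong generators, with weights between $1$ and $D$. The lowest weight of $M^i$ is $h_i$, and $y=\operatorname{Im}\tau$. The letter $C$ denotes constants that may change from line to line.

## 2. Polynomial bounds for modes

For $a$ of weight $\Delta_a$, put $a_m=a_{(m+\Delta_a-1)}$. This operator lowers the level in an admissible module by $m$, and $o(a)=a_0$.

Let $M=\bigoplus_{n\ge0}M(n)$ be an admissible module generated by a finite-dimensional $M(0)$. A *word* is an expression $a^1_{m_1}\cdots a^s_{m_s}u$, with $a^i\in S$ and $u$ in a fixed basis of $M(0)$. For $M=V$ we take $u=\mathbf 1$.

The *degree* of a word is $\sum\Delta_{a^i}$, and its *height* is the largest level of a right-hand subword. It is a *creation word* if all $m_i<0$, and it is *ordered* if $m_1\le\dots\le m_s<0$. The *size* of a linear combination is the sum of the absolute values of its coefficients.

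The next lemma is a quantitative form of the spanning theorem of Karel and Li [KL].

**Lemma 4.** *We have $\dim M(n)\le Ce^{C\sqrt n}$. For $n\ge2$ there are norms $\|\cdot\|_n$ on $M(\le n)$, additive over the levels, with the following properties.*

*(a) If $v\in V$ is a creation word of weight $k\le n$, then every mode of $v$ between two levels $\le n$ has norm at most $n^{Ck}$.*

*(b) For $M=V$ we have $\|\mathbf 1\|_n=1$, and each $v\in V_{\le n}$ is a combination of creation words of weight $\le n$, of size at most $\|v\|_n$.*

*Proof.* **Step 1: composite fields.** Let $v=a_{-e}b$ be a creation word of weight $k$, and write $a_{-e}=a_{(j)}$. Apply
$$(a_{(j)}b)_{(m)}=\sum_{i\ge0}(-1)^i\binom ji\big(a_{(j-i)}b_{(m+i)}-(-1)^jb_{(j+m-i)}a_{(i)}\big)$$
between two levels $\le h$. In the first product the mode of $a$ raises the level, so the intermediate level is $\le h$. In the second product it is $\le h+D$. Only $i\le h+D$ contribute, and $|\binom ji|\le2^D(i+1)^e$. Induction on the length of $v$ gives:

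$(*)$ Between levels $\le h$, a mode of $v$ is a combination, of size $\le(h+k+2)^{Ck}$, of products that contain one mode of each letter of $v$ and pass only through levels $\le h+Dk$.

**Step 2: sorting.** In a word of height $\le h$, interchange adjacent modes $a_mb_{m'}$ with $m>m'$. This does not increase the height. The error comes from
$$[a_m,b_{m'}]=\sum_{j\ge0}\binom{m+\Delta_a-1}{j}(a_{(j)}b)_{m+m'}.$$
Each $a_{(j)}b$ is a fixed combination of monomials of weight $<\Delta_a+\Delta_b$, and the degree of a monomial is at most its weight. By $(*)$, the error is a combination of size $\le(h+2)^C$ of words of smaller degree and of height $\le h+2D^2$.

A word of degree $e$ is sorted by at most $e^2$ interchanges. In the sorted word, positive modes kill $u$ and zero modes act on $M(0)$. Hence ordered words span $M$. Counting coloured partitions gives the dimension bound.

**Step 3: the norm.** Put $n'=(D+1)n$, $g=D(n'+1)$ and $H=n'+2D^2g$. Choose $\lambda$, polynomially bounded in $n$, which exceeds both $2g^2(H+2)^C$ and the $\ell^1$ operator norms of the $a_0$, $a\in S$, on $M(0)$. On $M(\le n')$ define
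$$\|w\|_n=\min\Big\{\sum|c_i|\lambda^{\deg w_i}:\ w=\sum c_iw_i,\ w_i\text{ ordered words of level}\le n'\Big\}.$$
This is a quotient of a norm on a finite-dimensional space, so it is a norm. It satisfies (b).

We claim that a word of level $\le n'$, degree $e\le g$ and height $\le H-2D^2e$ has norm $\le2\lambda^e$. The sorted word contributes at most $\lambda^e$. By induction on $e$, the errors contribute at most $g^2(H+2)^C\cdot2\lambda^{e-1}\le\lambda^e$. This proves the claim.

An ordered word of level $\le n'$ has degree $\le Dn'$. The claim therefore shows that the modes of $a\in S$ between levels $\le n'$ have norm $\le2\lambda^D$. Now (a) follows from $(*)$. ∎

For a creation word $v$ of weight $\le n$, Lemma 4 gives
$$|\operatorname{tr}_{M^i(\ell)}o(v)|\le Ce^{C\sqrt\ell}(\ell+n)^{Cn}\le e^{n^C}e^{C\sqrt\ell}.$$
Summing over $\ell$, we find that the $Z_i$ converge and that
$$|Z_i(v,\tau)|\le e^{n^C}\|v\|_n\,e^{C|\tau|+C/y}\qquad(v\in V_{\le n}).\tag{1}$$

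## 3. Modular invariance

### Torus blocks

We recall some facts from [Z, §4] and [DLM3, §5] that need no cofiniteness. The operators
$$Y[a,z]=Y(e^{zL_0}a,e^z-1)=\sum a[n]z^{-n-1}$$
define a second vertex operator algebra structure on $V$, with conformal vector $\tilde\omega=\omega-\frac c{24}\mathbf 1$. Its weight spaces $V_{[k]}$ satisfy $\bigoplus_{k\le n}V_{[k]}=V_{\le n}$, and
$$L[0]=L_0+\sum_{k\ge1}\frac{(-1)^{k-1}}{k(k+1)}L_k.$$

For a Laurent series $f$, put $a\langle f\rangle=\operatorname{Res}_zf(z)Y[a,z]$. Let $\varphi=e^z/(e^z-1)$. Zhu's products are $a*b=a\langle\varphi\rangle b$ and $a\circ b=-a\langle\varphi'\rangle b$. In $A(V)$ we have $a*b-b*a=a\langle1\rangle b$.

Let $\wp$ be the Weierstrass function of the lattice $2\pi i(\mathbb Z+\mathbb Z\tau)$. At $q=0$ it equals $\frac1{12}-\varphi'$. Put $\theta=q\,d/dq$ and
$$\xi=\varphi-\sum_{n\ge1}\frac{q^n}{1-q^n}(e^{nz}-e^{-nz}).$$
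A *block* is a function $F(v,\tau)$, linear in $v\in V$ and holomorphic in $\tau$, such that
$$F(a\langle1\rangle b)=0,\qquad F(a\langle\wp\rangle b)=0,\qquad\theta F(v)=F(\tilde\omega\langle\xi\rangle v).\tag{2}$$
Zhu's recursion formulas show that the $Z_i$ are blocks. The group $SL_2(\mathbb Z)$ acts on blocks by
$$(F|\gamma)(v,\tau)=F(J^{-L[0]}v,\gamma\tau),\qquad J=\gamma_{21}\tau+\gamma_{22}.$$

Call a block *moderate* if, for some $C$,
$$|F(v,\tau)|\le e^{n^C}\|v\|_n\,e^{C|\tau|^2/y}\qquad(n\ge2,\ v\in V_{\le n},\ y\ge1).$$
Every $Z_i|\gamma$ is moderate. Indeed, $L[0]$ has norm $\le n^C$ on $V_{\le n}$, so $\|J^{-L[0]}\|\le\exp(n^{2C}+|\log J|^2)$. Also $1/\operatorname{Im}\gamma\tau=|J|^2/y$. Now apply (1).

### A substitute for Zhu's differential equation

Let $E(q)$ be a family of operators on $V$, holomorphic on a disc about $0$ of radius greater than $e^{-2\pi}$. Call it *tame* if there is $C$ such that, uniformly on some such disc,
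$$E(q)V_{\le n}\subset V_{\le n+C},\qquad\|E(q)v\|_N\le e^{N^C}\|v\|_N\quad(v\in V_{\le n},\ N\ge n+C).$$
Tame families are closed under sums and products. By Cauchy's estimates they are closed under $\theta$, and under division by $q$ when $E(0)=0$.

Let $Q$ be the minimal polynomial of the central element $\tilde\omega$ of $A(V)$. Its roots are simple, and they are the numbers $h_i-c/24$. Put $Tv=\tilde\omega*v$.

**Lemma 5.** *There are tame families $T_j$ and $E$, with $T_j(0)=T^j$, such that every block satisfies*
$$\theta^jF(v)=F(T_j(q)v),\qquad Q(\theta)F(v)=qF(E(q)v)\qquad(y\ge1).$$

*Proof.* For homogeneous $a$,
$$a\langle f\rangle=\operatorname{Res}_xf(\log(1+x))(1+x)^{\Delta_a-1}Y(a,x).$$
Suppose $f$ is holomorphic on $0<|z|\le\frac15$ and bounded by $e^{N^C}$ on $\frac1{20}\le|z|\le\frac15$. By Cauchy's estimates and Lemma 4(a), for fixed $a$ the operator $a\langle f\rangle$ has norm $\le e^{N^C}$ between weights $\le N$.

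In particular $T_1=\tilde\omega\langle\xi\rangle$ is tame. Put $T_{j+1}=\theta T_j+T_1T_j$. This gives the first assertion.

Call an operator $A$ *negligible* if there is a tame $E$ with $F(Av)=qF(E(q)v)$ for all blocks $F$. It remains to show that $Q(T)$ is negligible.

We have $\varphi'=\varphi(1-\varphi)$ and $\varphi(-z)=1-\varphi(z)$. Hence
$$\mathcal J=\operatorname{span}\{\varphi^{(j)}:j\ge1\}=\varphi(1-\varphi)\mathbb C[\varphi]$$
is stable under $z\mapsto-z$ and under multiplication by $\varphi$. For $f=\sum c_j\varphi^{(j)}\in\mathcal J$, put $f^\tau=\sum c_j\partial_z^{j-1}(\frac1{12}-\wp)$. The $c_j$ are read off directly from the principal part of $f$. By (2) and the $L[-1]$-derivative property, $F(a\langle f^\tau\rangle w)=0$. Moreover $f-f^\tau$ vanishes at $q=0$.

Fix $a,b\in V$. The Jacobi identity gives
$$(a\langle f\rangle b)\langle\varphi\rangle=\sum_{j\ge0}\frac1{j!}\Big((-1)^ja\langle f^{(j)}\rangle\,b\langle z^j\varphi\rangle-b\langle f^{(j)}(-z)\varphi\rangle\,a\langle z^j\rangle\Big).$$
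Take $f=\varphi'$ or $f=\varphi$. In every term the kernel $g$ of the left factor lies in $\mathcal J$, except for the term $a\langle\varphi\rangle b\langle\varphi\rangle$ when $f=\varphi$. Inside $F$ we may replace each such $g$ by $g-g^\tau$.

The resulting sum vanishes at $q=0$, and we check that it is tame. On $V_{\le n}$ only $j\le n+C$ contribute. In the $j$-th term, the right factor maps $V_{\le n}$ into $V_{\le n-j+C}$, and the left factor raises weights by at most $j+C$. All kernels are bounded by $e^{N^C}$ on the annulus above, by Cauchy's estimates.

Thus $v\mapsto(a\circ b)*v$ and $v\mapsto(a*b)*v-a*(b*v)$ are negligible. Put $w_0=\mathbf 1$ and $w_{j+1}=w_j*\tilde\omega$. By induction, $v\mapsto w_j*v-T^jv$ is negligible. If $Q(t)=\sum Q_jt^j$, then $\sum Q_jw_j$ is a finite sum of elements $a\circ b$. Hence $Q(T)$ is negligible. ∎

**Lemma 6.** *Let $F$ be a moderate block with $F(v,iy)=O(e^{-sy})$ for all $v$ and all $s$. Then $F=0$.*

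*Proof.* We first record an elementary estimate. Suppose that $G(iy)$ and its derivatives decay faster than every exponential, and that $|Q(\theta)G(iy)|\le Be^{-s(y-1)}$ for $y\ge1$. Then
$$|G(iy)|\le C\Big(B+\sum_{j<\deg Q}|\theta^jG(i)|\Big)e^{-(s-1)(y-1)},\tag{3}$$
where $C$ depends only on $Q$. To see this, choose $s'\in[s-1,s]$ at distance $\ge1/(2\deg Q+2)$ from $2\pi\operatorname{Re}\alpha$ for every root $\alpha$. Invert the factors $\theta-\alpha$ one at a time, integrating from $y=\infty$ if $s'>2\pi\operatorname{Re}\alpha$ and from $y=1$ otherwise.

Fix $v\in V_{\le n}$ and a large integer $k$. Let $C_0$ be a tameness constant for $E$ and for the $T_j$ with $j\le\deg Q$. Put $N=n+C_0(k+1)$, and let $C_1$ be a constant for which $F$ is moderate. For $0\le j\le k$ define
$$B_j=\sup\big\{|F(w,iy)|e^{(j-C_1)(y-1)}:\ y\ge1,\ w\in V_{\le n+C_0(k-j)},\ \|w\|_N\le1\big\}.$$
Then $B_0\le e^{N^C}$. Lemma 5 and (3) give $B_{j+1}\le e^{N^C}(B_j+1)$, because the factor $q$ improves the decay rate by $2\pi$ while (3) loses only $1$.

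By Lemma 4, $\|v\|_N$ is polynomially bounded in $N$. So there is $\kappa\ge1$ such that, for all large $k$,
$$|F(v,iy)|\le\exp\big(k^\kappa-(k-C_1)(y-1)\big).$$
Taking $k=\lfloor y^{1/\kappa}\rfloor$ gives $|F(v,iy)|\le\exp(-y^{1+2\delta})$ for large $y$, with $\delta=1/(4\kappa)$.

Consider the sector with vertex $i$ and opening $\pi/(1+\delta)$ about the imaginary axis. There $|\tau|^2/y\le Cy$, so $q^CF(v,\tau)$ is bounded for some $C$. In the variable $(-i\tau-1)^{1+\delta}$, this is a bounded holomorphic function on the right half-plane that decays faster than every exponential on the positive axis. It vanishes by the Phragmén–Lindelöf principle. ∎

### Proof of Theorem 3

We follow Zhu's argument with leading coefficients, using asymptotics in place of convergent expansions. Let $F$ be moderate. Put
$$s=\sup\{t:F(v,iy)=O(|q|^t)\text{ for all }v\}>-\infty,$$
and suppose that $s$ is finite. Choose $0<\delta<\frac12$ such that no root of $Q$ has real part in $(s,s+\delta]$.

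By Lemma 5, $Q(\theta)F(v)=O(|q|^{s+\delta})$. Solving this equation gives
$$F(v,iy)=\sum_{Q(\alpha)=0,\ \operatorname{Re}\alpha=s}c_\alpha(v)q^\alpha+O(|q|^{s+\delta}),$$
together with the termwise differentiated expansion of $\theta F(v)$. Roots of smaller real part do not occur, by the definition of $s$. In particular, $s$ is the real part of a root.

Comparing leading terms in (2) shows that $c_\alpha$ is a symmetric functional on $A(V)$ and that $c_\alpha(Tv)=\alpha c_\alpha(v)$. By semisimplicity, $c_\alpha$ is a combination of the traces on those $M^i(0)$ with $h_i-c/24=\alpha$.

Subtracting the corresponding combination of the $Z_i$ increases $s$. After finitely many steps $s=\infty$, and then the remainder is zero by Lemma 6. So every moderate block, and in particular every $Z_i|\gamma$, lies in the span of the $Z_i$. The $Z_i$ are linearly independent, as their leading terms show. ∎

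## 4. From modular invariance to $C_2$-cofiniteness

Assume condition (1) of Theorem 1. Let $(\ ,\ )$ be the nondegenerate invariant form on $V$ with $(\mathbf 1,\mathbf 1)=1$.

Let $\chi$ be a character of the commutative algebra $V/C_2(V)$, viewed as a functional on $V$. Thus
$$\chi(a_{(-n)}b)=\delta_{n,1}\chi(a)\chi(b)\qquad(n\ge1).\tag{4}$$
Define $v_n\in V_n$ by $(v_n,w)=\chi(w)$ for $w\in V_n$, and put $u=\chi(\omega)$. By (4),
$$L_1v_n=0,\qquad L_2v_n=uv_{n-2},\qquad L_kv_n=0\quad(k\ge3).\tag{5}$$

**Proposition 7.** *There is $C$ such that, for every irreducible $M$, the mode of $v_n$ mapping $M(m)$ to $M(m')$ is zero whenever $m+m'<n-C$.*

We first reformulate this. Let $M$ have lowest weight $h$ and contragredient $M'$. Skew-symmetry and adjunction [FHL, §5] give an intertwining operator $\mathcal Y$ of type $\binom V{M\ M'}$ with
$$(v,\mathcal Y(w,1)w')=\langle e^{L_1}w',Y_M(v,-1)e^{L_1}e^{\pi iL_0}w\rangle.$$
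The exponentials on the right are invertible on each space of vectors of level $\le m$. For $w\in M(m)$ and $w'\in M'(m')$ we have
$$z^{2h}\chi(\mathcal Y(w,z)w')=\sum_n(v_n,\mathcal Y(w,1)w')\,z^{n-m-m'}.\tag{6}$$
It therefore suffices to bound the degree of (6) in $z$, independently of $w$ and $w'$.

For $M=V$ we have $\mathcal Y=Y$, and the degree is $\le0$ by (4). The other modules are treated in Section 5.

### A bound on the order of vanishing

An *elliptic form of weight $k$* is a finite sum of terms $\wp^\alpha(\wp')^\beta f(\tau)$. Here $f$ is a holomorphic $\mathbb C^r$-valued form for $\rho$ of weight $k-2\alpha-3\beta\ge0$, whose $i$-th component lies in $q^{h_i-c/24}\mathbb C[[q]]$. Such a form has a pole of order $\le k$ at $z=0$.

Put $q_1=e^z$ and $q_2=qe^{-z}$, so that $q=q_1q_2$. For $|q_1|,|q_2|<1$,
$$\wp=\frac1{12}+\sum_{n\ge1}\frac{n(q_1^n+q_2^n-2q^n)}{1-q^n}.\tag{7}$$
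Hence the $i$-th component of an elliptic form is $q^{h_i-c/24}$ times a power series in $q_1,q_2$. The *order* of the form is the least total degree occurring in these $r$ series.

**Lemma 8.** *A nonzero elliptic form $G$ of weight $k$ has order $\ell\le k/3+C$, where $C$ depends only on $V$.*

*Proof.* Let $\varpi$ run over the half-periods $\pi i$, $\pi i\tau$, $\pi i(\tau+1)$. The functions $\wp''(\varpi,\tau)$ have no zeros on the upper half-plane. Their leading terms are $\frac18$, $2q^{1/2}$ and $-2q^{1/2}$.

Fix $j\ge0$. The $3r$ functions
$$\partial_z^jG_i(\varpi,\tau)/\wp''(\varpi,\tau)^\ell$$
span a space that is stable under $SL_2(\mathbb Z)$ in weight $w=k+j-4\ell$. At the last two half-periods $q_1=q_2=\pm q^{1/2}$. So all these functions and their $\theta$-derivatives are $O(|q|^{-C_0})$ in vertical strips, where $C_0=\max|h_i-c/24|$.

Suppose that the space has dimension $e\ge1$. We use the Wronskian argument of [Ma]. Every character of $SL_2(\mathbb Z)$ has order dividing $12$. So the twelfth power of the Wronskian of a basis is a nonzero weakly holomorphic modular form of weight $12e(w+e-1)$. Its order at the cusp is at least $-12eC_0$. The valence formula gives $w\ge-C_1$, where $C_1=12C_0+3r$.

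Thus $G$ vanishes to order at least $4\ell-k-C_1$ at each of the three half-periods. A nonzero component has at most $k$ zeros on the torus. Hence $3(4\ell-k-C_1)\le k$. ∎

### Proof of Theorem 1, given Proposition 7

Suppose that $V/C_2(V)$ is infinite-dimensional. It is generated as an algebra by $S$, so some character $\chi$ is nonzero on an element of $S$. Then $v_n\ne0$ for infinitely many $n$.

**Case $u\ne0$.** By (5), $L[0]v_n=nv_n-\frac u6v_{n-2}$. Hence
$$\tilde v_n=\sum_j\frac{(-u/12)^j}{j!}v_{n-2j}$$
lies in $V_{[n]}$. For even $n$ consider
$$G=\sum_j\frac{(u\wp)^j}{j!}Z(\tilde v_{n-2j},\tau)=\sum_j\frac{u^j(\wp-\frac1{12})^j}{j!}Z(v_{n-2j},\tau).$$
The first expression shows that $G$ is an elliptic form of weight $n$. It is nonzero, because the coefficient of $\wp^{n/2}$ is a nonzero multiple of $Z(\mathbf 1,\tau)$.

By (7) and Proposition 7, the $j$-th term of the second expression has order at least $j+(n-2j-C)\ge n/2-C$. For large $n$ this contradicts Lemma 8.

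**Case $u=0$.** Now $v_n\in V_{[n]}$. Take $n$ large with $v_n\ne0$. Choose $w\in V_{[n]}$ whose component $w_n\in V_n$ satisfies $(v_n,w_n)\ne0$. Put
$$G_i=\operatorname{tr}_{M^i}Y(w,1)Y(e^{zL_0}v_n,e^z)q^{L_0-c/24}.$$
Zhu's two-point formula [Z, §4.3] reads
$$G=Z(v_n[-1]w,\tau)+\sum_{j\ge1}\wp_{j+1}(z,\tau)Z(v_n[j]w,\tau).$$
Here $\wp_j$ is the elliptic function $z^{-j}+O(z)$ with poles only on the lattice. So $G$ is an elliptic form of weight $2n$. It is nonzero, because $v_n[2n-1]w=(-1)^n(v_n,w_n)\mathbf 1$.

In the trace, the coefficient of $q_1^{m'}q_2^m$ factors through the mode of $v_n$ from $M^i(m)$ to $M^i(m')$. By Proposition 7, $G$ has order at least $n-C$. Lemma 8 bounds the order by $2n/3+C$, a contradiction.

Hence $V$ is $C_2$-cofinite. It is rational by McRae's theorem quoted in Section 1. ∎

### Proof of Theorem 2

If $A(V)=\mathbb C$, then $\omega$ is zero in $A(V)$. A nonzero proper ideal of $V$ would have positive lowest weight, so $V$ is simple. It is the only irreducible module, so $V\cong V'$. It is $C_1$-cofinite as a module because $a=a_{(-1)}\mathbf 1$.

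The preceding argument therefore applies. It needs Proposition 7 only for $M=V$, which was proved above. ∎

## 5. Proof of Proposition 7

We keep condition (1) of Theorem 1 and fix $\chi$. The series (6) satisfy differential equations on $\mathbb C^\times$. The main task is to show that these equations are regular singular at infinity. A related Laurent polynomiality argument, for finite group orbifolds, appears in [GS].

### 5.1 The module category

Let $\mathcal C$ be the category of grading-restricted generalized $V$-modules. Every nonzero subquotient of an object contains a vector of some weight $h_i$. So all objects have finite length, and hence they are $C_1$-cofinite.

**Lemma 9.** *An admissible module generated by one homogeneous vector lies in $\mathcal C$. The category $\mathcal C$ has enough projectives.*

*Proof.* Let $w$ be the generator, of level $N$. We show by induction on $N$ that all levels are finite-dimensional. By induction this holds for the submodule generated by the $a_jw$ with $a\in S$ and $0<j\le N$. In the quotient, the sorting procedure of Lemma 4 shows that $w$ lies in the lowest level. That level is $A(V)w$, so Lemma 4 applies to the quotient.

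The difference between $L_0$ and the level operator is a module endomorphism. It satisfies a polynomial equation, because it does so on $w$. Hence the module lies in $\mathcal C$.

There is a universal admissible module generated by a vector of level $N$: take the diagonal vector in the levelwise product of all such modules. Let $N\ge\max\operatorname{Re}(h_i-h_j)$. The summand whose generator has generalized weight $h_i$ represents the exact functor "generalized $L_0$-eigenspace of eigenvalue $h_i$". This summand is projective and maps onto $M^i$. ∎

The $C_1$-cofinite modules form a braided tensor category under the Huang–Lepowsky–Zhang product $\boxtimes$; see [H2]. McRae [M2] proves that this category is rigid if $V$ is simple and self-contragredient and the category is closed under contragredients. So $\mathcal C$ is a finite braided tensor category.

We use the following standard facts [EGNO, §§4.2, 4.5, 6.1]. The product $\boxtimes$ is exact, and $Y\boxtimes P$ is projective whenever $P$ is. Let $d$ be the Frobenius–Perron dimension, and let $P_i$ be the projective cover of $M^i$. The virtual projective $R=\sum d(M^i)P_i$ satisfies
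$$Y\boxtimes R=d(Y)R.\tag{8}$$

Let $\mathfrak m$ be the kernel of $d$ on the complexified Grothendieck ring. Then
$$\mathfrak m=\mathfrak m^2.\tag{9}$$
Indeed, multiplication by $b=\sum[M^i]$ has a strictly positive matrix, so $d(b)$ is an algebraically simple eigenvalue. Hence $b-d(b)\in\mathfrak m$ acts invertibly on $\mathfrak m$.

### 5.2 Differential equations

We adapt Huang's construction [H1]. Let $X_1,\dots,X_k\in\mathcal C$ and $K=\mathbb C(z_1,\dots,z_k)$. Fix an admissible grading on each $X_i$, and write $|w|$ for the total level of a homogeneous tensor $w$.

For $a\in V$ and a rational function $g(\zeta)$ with finite poles only at the $z_i$, put
$$a\{g\}=\sum_i\operatorname{Res}_xg(z_i+x)Y(a,x)^{(i)}.$$
The superscript indicates the tensor factor. Let $\mathcal H(X_1,\dots,X_k)$ be the quotient of $K\otimes X_1\otimes\dots\otimes X_k$ by the relations
$$a\{g\}w=g_1\chi(a)w\qquad\text{whenever }g=g_1\zeta^{-1}+O(\zeta^{-2})\text{ at }\infty.\tag{10}$$
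The commuting operators $\nabla_i=\partial_{z_i}+L_{-1}^{(i)}$ satisfy $[\nabla_i,a\{g\}]=a\{\partial_{z_i}g\}$, so they act on $\mathcal H$. For a set $I$ of indices put $\nabla_I=\sum_{i\in I}\nabla_i$.

Taking $g=(\zeta-z_i)^{-1}$ in (10) gives
$$a_{(-1)}^{(i)}w=\chi(a)w+\sum_{l\ne i}\sum_{j\ge0}(z_i-z_l)^{-j-1}a_{(j)}^{(l)}w.\tag{11}$$
Let $\mathcal O=\mathbb C[(z_i-z_l)^{-1}]$, with generators of degree $1$. Choose finite homogeneous bases of the $X_i$ modulo their $C_1$-subspaces, and let the $e_\alpha$ be the resulting pure tensors. By (11) and induction on the level, every homogeneous tensor $w$ satisfies
$$w=\sum_\alpha c_\alpha e_\alpha\ \text{ in }\mathcal H,\qquad c_\alpha\in\mathcal O,\quad\deg c_\alpha\le|w|-|e_\alpha|.\tag{12}$$
In particular, $\mathcal H$ is finite-dimensional over $K$.

### 5.3 Collision of two points

**Lemma 10.** *Put $W=X_1\boxtimes X_2$, $\varepsilon=z_1-z_2$ and $K'=\mathbb C(z_2,\dots,z_k)$. Let $\mathcal H=\mathcal H(X_1,\dots,X_k)$ and $\mathcal H'=\mathcal H(W,X_3,\dots,X_k)$. Then $\dim_K\mathcal H=\dim_{K'}\mathcal H'$.*

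*If $I$ contains both or neither of $1,2$, then $\mathcal H$ has a basis in which the matrix of $\nabla_I$ is regular at $\varepsilon=0$. Its value there is a matrix of $\nabla_{I\setminus\{1\}}$ on $\mathcal H'$.*

*Proof.* **Step 1: formal solutions.** By (12), the $K'[[\varepsilon]]$-span of the $\varepsilon^{|e_\alpha|}e_\alpha$ is stable under $\varepsilon\nabla_1$. So $\varepsilon=0$ is a regular singularity.

After extension of scalars to $\overline{K'}((\varepsilon))$, the generalized eigenspaces $U_s$ of $\varepsilon\nabla_1$ are finite-dimensional over $\overline{K'}$. They are stable under $\nabla_1+\nabla_2,\nabla_3,\dots,\nabla_k$. Taking traces shows that the eigenvalues $s$ lie in $\mathbb C$. Thus $U=\bigoplus_{0\le\operatorname{Re}s<1}U_s$ is defined over $K'$, and $\mathcal H\otimes_KK'((\varepsilon))=U((\varepsilon))$.

The dual of $U$ is the space $\mathrm{Sol}$ of $K$-linear maps
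$$\Phi:\mathcal H\to K'((\varepsilon))[\varepsilon^{\mathbb C},\log\varepsilon],\qquad\Phi\nabla_1=\partial_\varepsilon\Phi.$$
We will identify $\mathrm{Sol}$ with the dual of $\mathcal H'$, compatibly with $\nabla_I$. The required basis is then obtained by approximating a basis of $U$ by elements of $\mathcal H$ modulo $\varepsilon U[[\varepsilon]]$.

Let $\mathcal Y$ be the canonical intertwining operator of type $\binom W{X_1\,X_2}$. For a functional $\sigma$ on $\mathcal H'$, put
$$\Phi_\sigma(w_1\otimes w_2\otimes w)=\sigma(\mathcal Y(w_1,\varepsilon)w_2\otimes w).$$
The Jacobi identity and the $L_{-1}$-properties of $\mathcal Y$ show that $\Phi_\sigma\in\mathrm{Sol}$ and that $\sigma\mapsto\Phi_\sigma$ respects $\nabla_I$. This map is injective because the coefficients of $\mathcal Y$ span $W$. It remains to prove surjectivity.

**Step 2: a criterion for membership in $W'$.** Place $X_1,X_2$ at the points $1,0$. Let $\mathfrak n$ be the span of the operators $a\{g\}$ on $X_1\otimes X_2$ with $a\in V_{>0}$ and $g(\infty)=0$.

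Call $f\in(X_1\otimes X_2)^*$ *compatible* if, for each $a$, we have $f\circ a\{g\}=0$ for all $g$ vanishing to sufficiently high order at infinity. This is the $P(1)$-compatibility condition. By [HLZ, §5.2]:

- The compatible functionals form a weak $V$-module. Its modes span the same space as the transposes of the $a\{\zeta^j\}$, and $L_0$ is the transpose of $\omega\{\zeta\}$.
- Every submodule that lies in $\mathcal C$ is contained in $W'$, which is embedded by means of $\mathcal Y(\cdot,1)$.

We claim that *a compatible generalized $L_0$-eigenvector killed by a power of $\mathfrak n$ lies in $W'$.* This condition is modelled on the smooth vectors of Kazhdan and Lusztig [KaLu]. We have
$$[a\{g\},b\{\tilde g\}]=\sum_{l\ge0}(a_{(l)}b)\{g^{(l)}\tilde g/l!\}.$$
If $g=O(\zeta^j)$ at infinity with $j\ge-1$, induction on $j$ and $m$ gives
$$a\{g\}\,\mathfrak n^m(X_1\otimes X_2)\subset\mathfrak n^{m-j-1}(X_1\otimes X_2).$$
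So the compatible functionals killed by a power of $\mathfrak n$ form a weak submodule.

Start with a nonzero generalized eigenvector in this submodule. Repeatedly composing with operators $a\{\zeta^{-n}\}\in\mathfrak n$ lowers its weight, and eventually gives a nonzero functional killed by $\mathfrak n$. The functionals killed by $\mathfrak n$ form a finite-dimensional space, by the reduction used for (12). Hence the weights are bounded below. The claim now follows from Lemma 9.

**Step 3: surjectivity.** Given $\Phi\in\mathrm{Sol}$, write
$$\Phi(\varepsilon^{L_0}w_1\otimes\varepsilon^{L_0}w_2\otimes w)=\sum_{s,l}f_{w,s,l}(w_1\otimes w_2)\,\varepsilon^s(\log\varepsilon)^l.$$
The exponents $l$ are bounded. By (12), $f_{w,s,l}=0$ unless $\operatorname{Re}s+|w|\ge-C$. The equation $\Phi\nabla_1=\partial_\varepsilon\Phi$ says that
$$f_{w,s,l}\circ\omega\{\zeta\}=sf_{w,s,l}+(l+1)f_{w,s,l+1}.\tag{13}$$

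Let $a$ have weight $\Delta\ge1$. Let $g$ have poles only at $0,1$ and vanish to order $n\ge1$ at infinity. Apply (10) to the function $g((\zeta-z_2)/\varepsilon)$. Its expansions at $z_3,\dots,z_k,\infty$ are divisible by $\varepsilon^n$, and conjugation by $\varepsilon^{L_0}$ contributes a further factor $\varepsilon^{\Delta-1}$.

It follows that $f_{w,s,l}\circ a\{g\}$ is a $K'$-combination of functionals $f_{w',s',l}$ with
$$|w'|\le|w|+\Delta-1,\qquad\operatorname{Re}s'\le\operatorname{Re}s-(\Delta-1+n).$$
Thus $\operatorname{Re}s+|w|$ drops by at least $n$. Therefore each $f_{w,s,l}$ is compatible and is killed by a power of $\mathfrak n$.

Apply Step 2 after composing with arbitrary $\mathbb C$-linear maps $K'\to\mathbb C$. It shows that $f_{w,s,0}$ is a $K'$-valued functional on the weight-$s$ subspace of $W$. Together these functionals define a functional $\sigma$ on $W\otimes X_3\otimes\dots\otimes X_k$, and $\Phi=\Phi_\sigma$ by (13).

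Finally, take $g$ with poles only at $z_2,\dots,z_k$. By the Jacobi identity, the relations (10) for $\Phi$ give the relations (10) for $\sigma$ on all coefficients of $\mathcal Y$. These coefficients span $W$, so $\sigma$ descends to $\mathcal H'$. ∎

We record two consequences.

**(A)** If one entry is projective, then $\mathcal H$ is exact in each of the other entries. Indeed, $\mathcal H$ is right exact. By Lemma 10 its dimension equals that of $\mathcal H(X_1\boxtimes\dots\boxtimes X_k)$. Short exact sequences split after tensoring with a projective, so the dimensions add.

**(B)** Inserting $\mathbf 1$ identifies $\mathcal H(\dots,V,\dots)$ with the scalar extension of the system with that entry omitted. The map is surjective by (11), and the dimensions agree by Lemma 10.

### 5.4 Regularity at infinity

By partial fractions, $\mathcal H(X,Y)$ is defined over $\mathbb C(z)$, where $z=z_1-z_2$.

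**Proposition 11.** *For irreducible $X$ and $Y$, the connection $\nabla_1$ on $\mathcal H(X,Y)$ is regular singular at $z=\infty$.*

*Proof.* We use Katz's theorem [K, Theorem 13.0]. Consider a connection on an open subset of the line, defined over a finitely generated subring $B\subset\mathbb C$. If its $p$-curvature is nilpotent modulo every maximal ideal of $B$, then all its singularities are regular.

The system $\mathcal H(X,Y)$ is a quotient of some $\mathcal H(X,P_i)$, so it suffices to treat these. Let $N$ be the sum of their dimensions, and let $1\le j\le N$.

The argument below involves only finitely many systems $\mathcal H$, maps between them, and instances of (8), (9), (12) and Lemma 10. Choose $B$ so that all these data are defined over $B$ and remain valid modulo every maximal ideal. This is achieved by inverting a nonzero coefficient of each denominator and of each relevant minor. We also invert $d(R)$ and all the positive numbers $\sum_in_id(M^i)$ with integers $0\le n_i\le N$.

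Reduce modulo a maximal ideal, with residue field $\mathbb F$ of characteristic $p$. The operators $\psi_I=\nabla_I^p=\sum_{i\in I}\nabla_i^p$ are $\mathbb F(z_1,\dots,z_k)$-linear. Put $t_I=\operatorname{tr}\psi_I^j$.

**Step 1: three properties of $t_I$.**

(a) *The function $t_I$ is integral over $\mathbb F[(z_i-z_l)^{-1}]$. It is a constant $t_I(\infty)$ plus homogeneous terms whose degrees in the $z_i$ lie in $[-jp,-1]$.*

By (12), $\nabla_I$ lifts to the free module on the $e_\alpha$, with the coefficient of $e_\beta$ in $\nabla_Ie_\alpha$ of degree $\le|e_\alpha|-|e_\beta|+1$ in the $(z_i-z_l)^{-1}$. The $p$-th power of this lift has entries of degree $\le|e_\alpha|-|e_\beta|+p$. So the $m$-th coefficient of its characteristic polynomial has degree $\le mp$. The eigenvalues of $\psi_I$ are among the roots of this polynomial. This gives integrality and the degree bounds. The part of $t_I$ of degree zero is algebraic over $\mathbb F$, so it is constant.

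(b) *If $i,l$ are both in $I$ or both outside $I$, then $t_I$ has no pole along $z_i=z_l$. Its restriction there is the corresponding trace for the system with $X_i,X_l$ replaced by $X_i\boxtimes X_l$.*

This follows from Lemma 10.

(c) *The function $t_{\{1\}}$ is a polynomial of degree $\le j$ in the variables $u_i=(z_1-z_i)^{-p}$.*

By (a) and (b), it is a Laurent polynomial in the $z_1-z_i$. By integrality it has degree $\le0$ in each of them. It is killed by every $\partial_{z_i}$, because $\psi_{\{1\}}$ commutes with every $\nabla_i$. The degree bound comes from (a).

**Step 2: a finite difference principle.** Let $f(Y,P)$, with values in an $\mathbb F$-vector space, be additive on exact sequences in $Y$ and additive in the projective $P$. For simple $Y_1,\dots,Y_{j+1}$ and $A\subset\{1,\dots,j+1\}$, put $Y_A=\boxtimes_{i\in A}Y_i$. Suppose that we always have
$$\sum_A(-1)^{|A^c|}f(Y_A,Y_{A^c}\boxtimes P)=0.\tag{14}$$
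Taking $P=R$ and using (8) gives $f\big(\prod_i([Y_i]-d(Y_i)),R\big)=0$. These products span $\mathfrak m^{j+1}$, which equals $\mathfrak m$ by (9). Therefore
$$f(Y,R)=d(Y)f(V,R).\tag{15}$$
We apply this twice. In both cases the additivity follows from (A).

**Step 3: the constant term.** Let $f_0(Y,P)$ be $t_{\{1\}}(\infty)$ for the system $(Y,P)$.

In the system $(V,Y_1,\dots,Y_{j+1},P)$, let $I$ consist of the position of $V$ and the positions of the $Y_i$ with $i\in A$. Then $t_I$ is a polynomial of degree $\le j$ in the indicator vector of $A$, so its alternating sum over $A$ is zero. By (a) and (b), $t_I(\infty)=f_0(Y_A,Y_{A^c}\boxtimes P)$. Thus $f_0$ satisfies (14).

The space $\mathcal H(V,P)$ is spanned by the vectors $\mathbf 1\otimes w$, which $\nabla_1$ kills. So $f_0(V,P)=0$, and (15) gives $f_0(X,R)=0$.

**Step 4: the other terms.** Using (c), write $t_{\{1\}}$ as $\phi(P;u)$ for the system $(X,P)$, and as $f(Y,P;u,u')$ for the system $(X,Y,P)$.

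Consider the polynomial $t_{\{1\}}$ for the system $(X,V,Y_1,\dots,Y_{j+1},P)$. Set the variables belonging to $V$ and to the $Y_i$ with $i\in A$ equal to $u$, and set the others equal to $u'$. By (b), the result is $f(Y_A,Y_{A^c}\boxtimes P;u,u')$. A $(j+1)$-fold difference of a polynomial of degree $\le j$ vanishes, so $f$ satisfies (14).

By (15) and (B),
$$f(Y,R;u,u')=d(Y)\phi(R;u').$$
Take $Y=R$. The symmetry between the last two entries gives $d(R)\phi(R;u')=d(R)\phi(R;u)$. So $\phi(R;u)$ is constant. Its value is $f_0(X,R)$, which is zero by Step 3.

**Step 5: nilpotence.** We have shown that
$$\sum_id(M^i)\operatorname{tr}\big(\psi_{\{1\}}^j\mid\mathcal H(X,P_i)\big)=0\qquad(1\le j\le N).$$
Suppose that a nonzero eigenvalue occurs, with multiplicity $n_i$ on $\mathcal H(X,P_i)$. The Vandermonde determinant forces $\sum n_id(M^i)=0$ in $\mathbb F$. This number is invertible in $B$, a contradiction.

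So all the $p$-curvatures are nilpotent, and Katz's theorem applies. ∎

### 5.5 End of the proof

Let $M$ and $\mathcal Y$ be as in (6). By (4) and the Jacobi identity,
$$\Phi(w\otimes w')=\chi(\mathcal Y(w,z)w')$$
is a formal solution of $\mathcal H(M,M')$.

By (12), the functions $z^{|e_\alpha|}\Phi(e_\alpha)$ satisfy a linear system with at most a simple pole at $0$ and no other finite singularity. Hence each $z^{2h}\Phi(e_\alpha)\in\mathbb C((z))$ converges on all of $\mathbb C^\times$. By Proposition 11 it has polynomial growth at infinity, so it is a Laurent polynomial.

By (12) again, every series (6) is a $\mathbb C[z^{-1}]$-combination of these finitely many Laurent polynomials. Its degree is therefore bounded independently of $w$ and $w'$. This proves Proposition 7 and completes the proof of Theorem 1. ∎
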